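# Complete hyperbolic Stein manifolds and bounded domains with an arbitrary Lie group of automorphisms

Claude

*Autonomous unpublished manuscript*

2020 *Mathematics Subject Classification.* 32M05, 32Q28, 32Q45.

**Abstract.** Winkelmann showed that each connected Lie group $G$ is the automorphism group of a complete hyperbolic Stein manifold $\Omega$, and conjectured that connectedness is unnecessary. For connected $G$ of dimension $n\ge2$, Kan obtained $\dim_{\mathbb C}\Omega=n$. Whether $\Omega$ can be a bounded domain has been open even for connected groups.

We settle both questions. Every Lie group of dimension $n\ge0$ with countably many components is the automorphism group of a complete hyperbolic Stein manifold of dimension $n+1$, and this bound is optimal for every $n$. It is also the automorphism group of a bounded, complete hyperbolic domain of holomorphy in $\mathbb C^{2n+3}$.

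## 1. Introduction

The automorphisms of a connected Kobayashi hyperbolic manifold, for instance a bounded domain, form a Lie group with at most countably many components. The realization problem asks which groups arise in this way.

Bedford–Dadok [B-D] and Saerens–Zame [S-Z] realized compact Lie groups by bounded domains. Countable discrete groups are realized by Riemann surfaces ([Gr], [W1]). Winkelmann [W2] realized every connected Lie group by a complete hyperbolic Stein manifold, and conjectured in §1.1 of that paper that the same holds for groups with finitely or countably many components. Kan [K] lowered the complex dimension to $\dim G$ for connected $G$ of dimension at least two, and left the disconnected case open.

Less is known for bounded domains. Shabat and Tumanov treated connected linear groups [S-T1], some non-linear examples [S-T2], and a class containing all connected semisimple groups [S-T3]. They describe the general question as largely open.

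Our results are the following. Throughout, Lie groups have at most countably many components, and $\operatorname{Aut}(\Omega)=G$ means an isomorphism of Lie groups.

**Theorem A.** *Let $G$ be a Lie group of dimension $n\ge0$. For every $m\ge n+1$ there is a connected complete hyperbolic Stein manifold $\Omega$ of dimension $m$ with $\operatorname{Aut}(\Omega)=G$. The action is free and proper, with totally real orbits.*

*The bound $n+1$ is optimal for every $n$: the group $(S^1)^n\times\mathbb Z/2$ acts effectively on no connected Stein manifold of dimension at most $n$.*

**Theorem B.** *If $m\ge 2n+3$, the manifold $\Omega$ in Theorem A can be taken to be a bounded domain in $\mathbb C^m$.*

Theorem A proves Winkelmann's conjecture. It also shows that removing connectedness from Kan's theorem costs exactly one dimension. By Theorem B, the automorphism groups of bounded domains are exactly the Lie groups with countably many components, and every countable group occurs in $\mathbb C^3$. Our domains do not have smooth boundary, and we do not know whether $2n+3$ is optimal.

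As in [K], we start from a tube around $G$ in a complexification. To join its components, we make it the fibre of a flat bundle over a plane domain and take a thin neighbourhood of a chain of loops. This accounts for the extra dimension. We then delete the fibres over a rapidly convergent sequence, which forces every automorphism to preserve each fibre. The shape of the fibres eliminates the remaining unwanted automorphisms. No boundary regularity theorem or Chern–Moser invariant is needed. For Theorem B we embed the fibres by a random holomorphic map, with exponential estimates, and thicken the image.

Several ingredients have precedents. Flat bundles and deleted fibres extend the use of coverings and punctures in [W1]. The use of distance-like functions follows work on covering spaces, such as [N], [G-H-S] and [Br]. Thickening an embedded $G$-manifold to a domain is used in [S-T2] and [S-T3]. Other borrowed techniques are credited where they occur.

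In §2 we construct the Stein tubes. In §3 we prove a subrigidity theorem for domains in them. Theorem A is proved in §4 and Theorem B in §5.

## 2. Existence of connected Stein tubes

Fix $G$, with identity component $G_0$ and Lie algebra $\mathfrak g$, and fix $m\ge n+1$. "Invariant" means $G$-invariant, and "psh" means plurisubharmonic.

Let $W\subset\mathfrak g$ be the open, $\operatorname{Ad}(G)$-stable set of those $\eta$ for which all eigenvalues of $\operatorname{ad}\eta$ have modulus less than $\pi$. On $G\times W$ consider the $\mathfrak g_{\mathbb C}$-valued form
$$\theta=e^{-i\operatorname{ad}\eta}\Big(g^{-1}dg+\frac{e^{i\operatorname{ad}\eta}-1}{\operatorname{ad}\eta}\,d\eta\Big).$$
The bracket has imaginary part $\frac{\sin\operatorname{ad}\eta}{\operatorname{ad}\eta}\,d\eta$, so $\theta$ is a real isomorphism on each tangent space. Near $g=g_1$, it is the pull-back of the Maurer–Cartan form of a complex Lie group with Lie algebra $\mathfrak g_{\mathbb C}$ under $(g,\eta)\mapsto \iota(g_1^{-1}g)\exp(i\eta)$, where $\iota$ is the natural local homomorphism. Hence $G\times W$ has a complex structure for which $\theta$ is a holomorphic coframe.

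Left translations preserve $\theta$, and their orbits are totally real. The maps $R_a(g,\eta)=(ga,\operatorname{Ad}(a^{-1})\eta)$ commute with left translations. They are holomorphic, since $R_a^*\theta=\operatorname{Ad}(a^{-1})\theta$. Put
$$Y=G\times W\times\mathbb C^{m-n-1},\qquad V=\mathfrak g\oplus\mathbb C^{m-n-1},$$
with both actions trivial on the last factor. We write points of $Y$ as $t=(g,y)$ with $y\in V$.

Let
$$\Sigma=\mathbb C\setminus(\tfrac\pi2+\pi\mathbb Z),\qquad S=\{s\in\Sigma:|\operatorname{Re}s|<\pi+1\}.$$
The group $\pi_1(\Sigma)$ is free on countably many generators, two of which generate $\pi_1(S)$. Choose a homomorphism $\pi_1(\Sigma)\to G$ which kills these two and whose image meets every component of $G$. It defines a flat bundle
$$z:Z_m\longrightarrow\Sigma$$
with fibre $Y$ and locally constant transition maps $R_a$. The group $G$ acts on the complex $m$-manifold $Z_m$ holomorphically, freely and properly, with totally real orbits. The function $z$ is invariant. Over $S$ the bundle is $Y\times S$, and $Z_m=Z_{n+1}\times\mathbb C^{m-n-1}$.

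Holomorphic vector bundles on the open Riemann surface $\Sigma$ are trivial. Applying this to the associated bundle with fibre $\mathfrak g_{\mathbb C}$ gives invariant holomorphic vector fields $\xi_1,\dots,\xi_n$ which frame the fibres of $Z_{n+1}$. Together with $\partial/\partial s$ and the coordinate fields of $\mathbb C^{m-n-1}$, they frame $Z_m$. Let $\omega$ be the Hermitian metric making this frame orthonormal, and $dV$ its volume. Both are invariant, and $dV$ is the squared modulus of a holomorphic volume form.

The function $v(s)=\log|\cos s|$ is harmonic on $\Sigma$, with critical set $\pi\mathbb Z$. We have
$$|\cos s|^2=\cos^2(\operatorname{Re}s)+\sinh^2(\operatorname{Im}s).\tag{2.1}$$
Thus $\Lambda=\{v=0\}$ is a chain of ovals, one around each puncture, touching at the points of $\pi\mathbb Z$. It is a deformation retract of $\Sigma$ and lies in the strip $\Pi=\{|\operatorname{Im}s|<1\}$. By the choice of holonomy, the *core*
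$$M=\{y=0,\ z\in\Lambda\}\subset Z_m$$
is connected.

The quotient $Z_m/G$ is a neighbourhood of the zero section in a flat real vector bundle $\mathcal V$ with fibre $V$. Give $\mathcal V$ a smooth Euclidean metric which is parallel over $S$ and over each strip $|\operatorname{Re}s-j\pi|<1$. Set
$$q=|y|^2+v(z)^2.$$
Take a smooth partition of unity $(\chi_j)_{j\in\mathbb Z}$ on $\mathbb R$ with $\chi_j=1$ on $[j\pi-1,j\pi+1]$ and $\operatorname{supp}\chi_j\subset(j\pi-2,j\pi+2)$. For a sequence $c=(c_j)$ of positive numbers, define
$$\varepsilon_c=\sum_j c_j\chi_j(\operatorname{Re}z),\qquad X_c=\{q<\varepsilon_c\}.$$

**Lemma 2.1.** *Every invariant neighbourhood of $M$ contains some $X_c$. There is a positive sequence $c^*\le1$ such that the following hold for all $c\le c^*$.*

1. *$X_c$ is connected and $z(X_c)\subset\Pi$. The set $\{q\le\varepsilon_c,\ |\operatorname{Re}z|\le R\}$ is compact modulo $G$ for every $R$.*
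2. *On $X_c$, the functions $q$ and $q-\varepsilon_c$ are psh, and strictly psh off $z^{-1}(\pi\mathbb Z)$. Near $z^{-1}(\pi\mathbb Z)$ they have the form $u(t)+v(s)^2$ in a flat trivialization, with $u$ strictly psh. The same holds near $\overline{X_c}$.*

*Proof.* As a function on $\mathcal V$, $q$ is proper over each compact range of $\operatorname{Re}s$, and its zero set is $M/G$. So any neighbourhood of $M/G$ in $\mathcal V$ contains $\{q\le\varepsilon_c\}$ when all $c_j$ are small enough. This gives the first assertion and all of (1) except connectedness.

To join a point of $X_c$ to $M$, first scale $y$ to zero, and then move $s$ vertically to $\Lambda$. By (2.1), this can be done with $v^2$ decreasing.

Near $M$, $q$ is a sum of squares of real functions $y_j,v$ vanishing on $M$. Its Levi form at a point of $M$ is therefore $2\sum|\partial y_j|^2+2|\partial v|^2$. If $z\notin\pi\mathbb Z$, a null vector is tangent to the fibre, and then spans a complex line tangent to the orbit. So it is zero. Likewise $|y|^2$ is strictly psh on $Y$ near $y=0$, for any Euclidean norm on $V$. Since the metric is parallel on the strips, (2) holds for $q$ near some closed set $\{q\le\varepsilon_{c^{**}}\}$ satisfying (1).

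On the strips, $\varepsilon_c$ is constant. Between two consecutive strips, this closed set is compact modulo $G$, and $q$ is strictly psh on it. So $q-\varepsilon_c$ is strictly psh there when the two relevant $c_j$ are small. ∎

For the rest of this section let $X=X_c$ with $c\le c^*$. Call a subset of $X$ *$G$-bounded* if it lies in $G\cdot K$ for some compact $K\subset X$. Call a function *moderate* if it is bounded on each $G$-bounded set.

The functions
$$q_0=q+|e^{iz}|^2,\qquad \lambda_0=1+q+|z|^2-\log(\varepsilon_c-q)$$
are smooth, invariant and strictly psh on $X$. The first is bounded. The second is at least $1$ and is proper on $X/G$. Composing $\lambda_0$ with a rapidly increasing convex function gives, for any moderate $\mu\ge 0$, a smooth invariant $\varphi$ with
$$\varphi\ge\mu,\qquad i\partial\bar\partial\varphi\ge\mu\,\omega.\tag{2.2}$$

We also need a function which grows along the orbits. Let $dg$ be a left Haar measure.

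**Lemma 2.2.** *There is a locally bounded function $\ell:G\to[0,\infty)$ with compact sublevel sets such that*
$$\ell(g^{-1})=\ell(g),\qquad \ell(gg')\le\ell(g)+\ell(g'),\qquad \int_Ge^{-\ell}\,dg<\infty.$$

*Proof.* Let $K_1\subset K_2\subset\cdots$ be compact symmetric neighbourhoods of $e$ whose interiors cover $G$. Cover $K_1K_j$ by $N_j$ left translates of $K_1$. Choose positive integers $l_j\to\infty$ with $\sum N_je^{-l_j}<1$, and set
$$\ell(g)=\min\{l_{j_1}+\dots+l_{j_r}: r\ge0,\ g\in K_{j_1}\cdots K_{j_r}\}.$$
Only integrability needs proof. By induction, $K_1K_{j_1}\cdots K_{j_r}$ is covered by $N_{j_1}\cdots N_{j_r}$ left translates of $K_1$. Hence
$$\int e^{-\ell}dg\le\operatorname{vol}(K_1)\sum_r\Big(\sum_jN_je^{-l_j}\Big)^r<\infty.\qquad∎$$

Since the action is proper, there is a smooth $\beta\ge0$ on $X$ with $\int_G\beta(g^{-1}x)\,dg=1$ whose support meets each $G\cdot K$, $K$ compact, in a compact set. Put
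$$\tau(x)=\lambda_0(x)+\int_G\ell(g)\beta(g^{-1}x)\,dg\ \ge1.$$
Replacing $x$ by $ax$ replaces $\ell(g)$ by $\ell(ag)$. Since $|\ell(ag)-\ell(g)|\le\ell(a)$ and $|\ell(ag)-\ell(a)|\le\ell(g)$, we obtain
$$|\tau(ax)-\tau(x)|\le\ell(a),\qquad \{\tau\circ a-\ell(a)\}_{a\in G}\ \text{ is bounded in } C^\infty(X).\tag{2.3}$$
Thus $\tau$ is proper, and its derivatives of positive order are moderate.

For $f\ge0$, Fubini's theorem gives $\int_X f\,dV=\int_X\beta(x)\int_Gf(ax)\,da\,dV(x)$. By Lemma 2.2 and (2.3), for each measurable moderate $\mu\geq0$ we therefore have
$$\int_X\mu\,e^{-\tau-\lambda}\,dV<\infty\tag{2.4}$$
when $\lambda$ is a sufficiently fast growing function of $\lambda_0$.

**Proposition 2.3.** *$X$ is Stein and hyperbolic.*

*Proof.* By (2.2) and (2.3), $\tau+\varphi$ is a strictly psh exhaustion for a suitable $\varphi$. So $X$ is Stein by Grauert's theorem. By Sibony [Si, Theorem 3], a manifold with a bounded smooth strictly psh function is hyperbolic, and $q_0$ is such a function. ∎

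We use Hörmander's estimate in the following form, valid on a Stein manifold with a holomorphic volume form [De]. Let $\varphi$ be smooth and strictly psh, and let $\varphi'$ be psh. For each $\bar\partial$-closed $(0,1)$-form $\alpha$ for which the right side below is finite, there is a solution of $\bar\partial u=\alpha$ with
$$\int|u|^2e^{-\varphi-\varphi'}dV\le\int|\alpha|^2_{i\partial\bar\partial\varphi}\,e^{-\varphi-\varphi'}dV.\tag{2.5}$$

**Proposition 2.4.** *There is a holomorphic function $h$ on $X$ such that $h-\tau$ is moderate.*

*Proof.* We use the change of weight in a minimal solution, as in Berndtsson–Charpentier [B-C].

Take a smooth $\kappa:\mathbb R\to\mathbb R$ with $0\le\kappa'\le1$, $\kappa(r)=r$ for $r\le-1$, and $\kappa(r)=0$ for $r\ge1$. Put $\tau_R=R+\kappa(\tau-R)$. Then $\tau_R-R$ has compact support, and $\tau_R=\tau$ on $\{\tau\le R-1\}$. The first two derivatives of $\tau_R$ have an invariant moderate bound independent of $R$.

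Let $\mu\ge|\bar\partial\tau|$ be continuous and invariant. By (2.2) and (2.4), there is one smooth invariant strictly psh $\varphi$ such that $I=\int\mu^2e^{-\tau-\varphi}dV<\infty$ and
$$i\partial\bar\partial(\varphi+\psi)\ge\omega+4i\,\partial\psi\wedge\bar\partial\psi$$
for all the functions $\psi=-\tau_{R'}\circ a^{-1}$, where $R'>0$ and $a\in G$.

Let $u_R$ be the solution of $\bar\partial u=\bar\partial\tau_R$ of least norm in $L^2(e^{-\varphi})$. Since $\psi$ is bounded, $u_Re^\psi$ is orthogonal to the holomorphic functions in $L^2(e^{-\varphi-\psi})$. So it is the minimal solution of its own $\bar\partial$-equation, and (2.5) gives
$$\begin{aligned}\int|u_R|^2e^{\psi-\varphi}dV&\le\int|\bar\partial\tau_R+u_R\bar\partial\psi|^2_{i\partial\bar\partial(\varphi+\psi)}e^{\psi-\varphi}dV\\&\le2\int|\bar\partial\tau_R|^2e^{\psi-\varphi}dV+\frac12\int|u_R|^2e^{\psi-\varphi}dV.\end{aligned}$$
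Absorb the last term, let $R'\to\infty$, and change variables by $a$. The holomorphic functions $h_R=\tau_R-u_R$ then satisfy
$$\int|h_R(ax)-\tau_R(ax)|^2e^{-\tau(x)-\varphi(x)}dV(x)\le4I\qquad(a\in G).$$
The case $a=e$ shows that $h_R$ converges locally uniformly to some $h$ along a sequence $R\to\infty$. By Fatou's lemma, the inequality holds for $h$ and $\tau$. By (2.3), the holomorphic functions $h\circ a-\ell(a)$ are bounded in $L^2_{\rm loc}$, hence locally uniformly bounded. Applying (2.3) again finishes the proof. ∎

## 3. Subrigidity of domains

We use the following standard facts [Ko]. The Kobayashi distance $k$ is the integrated form of the infinitesimal Kobayashi metric. On a hyperbolic manifold it induces the topology. A complete hyperbolic domain in $\mathbb C^m$ is pseudoconvex. Finally, by Cartan's theorem, if an automorphism of a connected hyperbolic manifold fixes a point, then the powers of its differential there are bounded, and the automorphism is the identity if that differential is.

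Call a connected invariant open set $D\subset X$ *admissible* if:

* (a) $D\cap\{|\operatorname{Re}z|\le R\}$ is $G$-bounded in $X$ for every $R$;
* (b) each $p\in\partial D$ has a neighbourhood $U$ and a function $f\in\mathcal O(U)$ with $f(p)=0$ and $\operatorname{Re}f<0$ on $D\cap U$.

For such a domain put
$$E=\{0\}\cup\{1/j!:j\ge1\},\qquad D_E=D\setminus z^{-1}(E).$$
The set $D_E$ is connected. Indeed, it is obtained by removing the hypersurface $z^{-1}(0)$ and then a closed hypersurface of what remains.

**Lemma 3.1.** *If $D$ is admissible, then $D$ and $D_E$ are complete hyperbolic and Stein.*

*Proof.* Let $(x_j)$ be $k_D$-Cauchy. Then $z(x_j)$ converges in $\Pi$, so by (a) the sequence lies in some $G\cdot K$. Since $k_X$ is invariant and induces the topology, the $k_X$-balls of some fixed radius centred on $G\cdot K$ are relatively compact in $X$. The sequence is $k_X$-Cauchy, so it converges to some $p\in X$.

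Suppose $p\in\partial D$. Take $U,f$ from (b), and choose $r>0$ so that $U$ contains the $k_X$-ball of radius $3r$ about $p$. A holomorphic disc in $D$ centred in the $2r$-ball maps $\{|\zeta|<\tanh r\}$ into $D\cap U$. So on the $2r$-ball, the infinitesimal metric of $D$ is at least $\tanh r$ times the pull-back by $f$ of the Poincaré metric of the left half-plane. For large $i,j$, almost minimizing paths from $x_i$ to $x_j$ stay in this ball. Thus $f(x_j)$ is Cauchy in the half-plane, contradicting $f(x_j)\to0$. Hence $D$ is complete.

A Cauchy sequence in $D_E$ converges in $D$, and its image under $z$ converges in the complete hyperbolic plane domain $\Pi\setminus E$. So $D_E$ is complete too.

The intersection of either domain with a coordinate ball has complete hyperbolic, hence pseudoconvex, components. A locally pseudoconvex domain in a Stein manifold is Stein [D-G]. ∎

**Lemma 3.2.** *Let $D$ be admissible, and let $H$ be a proper analytic subset of a connected complex manifold $Q$. Every holomorphic map $\Phi:Q\setminus H\to D$ extends to a holomorphic map $Q\to D$.*

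*Proof.* A holomorphic function on $Q\setminus H$ with values in a strip or a half-plane extends with values in the same domain. This follows from Riemann's extension theorem and the maximum principle, after mapping that domain to a disc.

Apply this first to $z\circ\Phi$. By (a), near a given $p\in H$ the map $\Phi$ takes values in a $G$-bounded set. On that set $h-\tau$ is bounded, so $\operatorname{Re}h$ is bounded below. Hence $h\circ\Phi$ extends near $p$, and $\tau\circ\Phi$ is bounded near $p$. Since $\tau$ is proper and $X$ is a closed submanifold of some affine space, $\Phi$ extends as a map to $X$.

If $\Phi(p)\in\partial D$, take $f$ from (b). Then $\operatorname{Re}f\circ\Phi$ has a local maximum $0$ at $p$ and is negative off $H$. This is impossible. ∎

**Theorem 3.3.** *Let $D$ be admissible and meet $z^{-1}(0)$. Every automorphism of $D_E$ extends to an automorphism $\Phi$ of $D$ with $z\circ\Phi=z$.*

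*Proof.* By Lemma 3.2, the automorphism and its inverse extend first to $D\setminus z^{-1}(0)$ and then to $D$. The extensions are mutually inverse. So $\Phi$ preserves $D\cap z^{-1}(E)$. It also preserves $D\cap z^{-1}(0)$, which is the set of points where $D\cap z^{-1}(E)$ is not locally connected.

Take polydisc coordinates $(t,s)$ with $s=z$ about a point of $D\cap z^{-1}(0)$, and put $f=z\circ\Phi$. For large $j$, the function $f(\cdot,1/j!)$ takes values in the countable set $E$, so it is constant. The identity theorem in $s$ gives $\partial f/\partial t\equiv0$. Thus $f=f(s)$ and $f(0)=0$. Also $f'(0)\ne0$, because $z\circ\Phi$ is a submersion.

Write $f(1/j!)=1/j'!$. Then $j!/j'!\to f'(0)$. If $j'\ne j$, this quotient is at least $j$ or at most $1/(j+1)$. So $j'=j$ for large $j$, and $f(s)=s$. As $D$ is connected, $z\circ\Phi=z$ everywhere. ∎

## 4. Realizing a Lie group as an automorphism group

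Fix any tube $X=X_{c'}$ with $c'\le c^*$. Let $y_1,\dots,y_r$ be real orthonormal coordinates on $V$ for the metric over $S$. Writing $y_j^+=\max(y_j,0)$, set
$$\rho(y)=|y|^2+\sum_{j=1}^r(y_j^+)^{\,j+3/2}.$$
This function is convex and $C^2$, and has the same 2-jet at $0$ as $|y|^2$. We also regard it as an invariant function on $Y$.

Choose $\delta>0$ with $2\delta<\min(c'_0,v(1)^2)$, so small that $\rho$ is strictly psh and $\rho\le2|y|^2$ on $\{|y|^2\le 2\delta\}\subset Y$. Choose $c$ with $c_j<c'_j$ for all $j$, with $c_0=2\delta$, and with $c_{\pm1}<\delta/2$. Let $D$ consist of the points of $X_c$ which satisfy
$$\rho(y)<\delta\quad\text{and}\quad\rho(y)+v(z)^2<2\delta\qquad\text{whenever }|\operatorname{Re}z|\le3.\tag{4.1}$$
On the part of $\overline{X_c}$ where $2\le|\operatorname{Re}z|\le3$, we have $\rho+v^2\le2q<\delta$. So (4.1) is automatic there, and $D$ is open. Over $|\operatorname{Re}z|<1$, the two inequalities in (4.1) imply $q<\varepsilon_c$, so they alone define $D$ there.

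**Lemma 4.1.** *$D$ is admissible.*

*Proof.* $D$ is invariant and contains $M$. The paths used in Lemma 2.1 preserve (4.1), so $D$ is connected. Condition (a) holds because $c_j<c_j'$ for all $j$.

At $p\in\partial D$, one of the functions $q-\varepsilon_c$, $\rho-\delta$, $\rho+v^2-2\delta$ vanishes and is negative on $D$ near $p$. It suffices to bound that function below near $p$ by a pluriharmonic function with the same value at $p$. A $C^2$ strictly psh function has such a minorant, given by its Levi polynomial. The function $v^2$ has the minorant $2v_0v-v_0^2$, where $v_0=v(z(p))$. By Lemma 2.1(2), these two cases and their sums cover all possibilities. ∎

**Theorem 4.2.** *$\Omega=D_E$ is a complete hyperbolic Stein manifold with $\operatorname{Aut}(\Omega)=G$.*

*Proof.* By Lemma 3.1 and Theorem 3.3, it remains to show that any $\Phi\in\operatorname{Aut}(D)$ with $z\circ\Phi=z$ belongs to $G$.

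*Step 1: near $s=0$, $\Phi$ does not depend on $s$.* Let $U$ be a small disc about $0$ on which $v^2<\delta$. The part of $D$ over $U$ is $G\times\{y:\rho(y)<\delta\}\times U$, and $G$ permutes its components transitively. After composing with an element of $G$, we may assume that $\Phi$ preserves $T\times U$, where
$$T=G_0\times\{y:\rho(y)<\delta\}.$$
Write $\Phi(t,0)=(\psi(t),0)$, so that $\psi\in\operatorname{Aut}(T)$. The automorphism $(\psi^{-1}\times\mathrm{id})\circ\Phi$ of $T\times U$ fixes $T\times\{0\}$ pointwise and preserves $s$. Its differential at a point of $T\times\{0\}$ is therefore unipotent. Having bounded powers, it is the identity. By Cartan's theorem, $\Phi=\psi\times\mathrm{id}$ on $T\times U$.

*Step 2: $\psi$ preserves $\rho$.* Let $t\in T$, and let $s\in[0,1)$ satisfy $\rho(t)+v(s)^2<2\delta$. Since $v^2$ increases on $[0,1)$, the segment $\{t\}\times[0,s]$ lies in $D$. Analytic continuation along it gives $\Phi(t,s)=(\psi(t),s)$. Hence $\rho(\psi(t))+v(s)^2<2\delta$.

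On $[0,1)$, the function $v^2$ takes every value in $[0,2\delta)$. It follows that $\rho\circ\psi\le\rho$. The same holds for $\psi^{-1}$, so $\rho\circ\psi=\rho$.

*Step 3: $\psi$ is a left translation.* The map $\psi$ preserves $\{\rho=0\}=G_0\times\{0\}$. After composing with an element of $G_0$, we may assume that it fixes $o=(e,0)$.

Put $H_j=T\cap\{y_j=0\}$. The set of points near which $\rho$ is not $C^{j+2}$ is $H_1\cup\dots\cup H_j$. So $\psi$ preserves these unions, and hence each $H_j$. Near a point of $H_j$ lying on no other $H_i$, the derivatives of $\rho$ of order $j+2$ are bounded on the side $y_j<0$ and are not all bounded on the side $y_j>0$. So $\psi$ also preserves the sides of $H_j$. By continuity,
$$\psi^*dy_j=b_j\,dy_j\ \text{ at } o,\qquad b_j>0.$$
The Hessian of $\rho$ at the critical point $o$ is $2\sum dy_j^2$, and $\psi$ preserves it. Thus every $b_j=1$.

The complex linear map $d\psi_o-\mathrm{id}$ therefore has image in $\bigcap\ker dy_j$. This is the tangent space of the orbit, which is totally real. So $d\psi_o=\mathrm{id}$, and Cartan's theorem gives $\Phi=\mathrm{id}$.

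Thus $G\to\operatorname{Aut}(\Omega)$ is a continuous bijective homomorphism. It is a homeomorphism because the action is free and proper. ∎

The next proposition completes the proof of Theorem A. Its argument belongs to the theory of Reinhardt domains; compare [B-B-D].

**Proposition 4.3.** *Let $\Gamma$ be a nontrivial finite group. Then $(S^1)^n\times\Gamma$ has no effective continuous action by automorphisms on a connected Stein manifold $\Omega$ of dimension at most $n$.*

*Proof.* Suppose there is such an action. For $\nu\in\mathbb Z^n$, let $\mathcal O_\nu$ be the space of holomorphic functions with $f(tx)=t^\nu f(x)$ for all $t\in(S^1)^n$. By Fejér's theorem, these spaces span a dense subspace of $\mathcal O(\Omega)$, so together they separate points. The set $P=\{\nu:\mathcal O_\nu\ne0\}$ is a semigroup, and it generates $\mathbb Z^n$ because the action is effective.

Choose nonzero $f_1,\dots,f_n$ with independent weights, and a point $x$ where none of them vanishes. Applying the forms $df_i/f_i$ shows that the $n$ generating vector fields of the torus are complex linearly independent at $x$. Thus $\dim\Omega=n$, and the orbit of $x$ is totally real of dimension $n$. An element of $\mathcal O_\nu$ vanishing at $x$ vanishes on this orbit, hence identically. So $\dim\mathcal O_\nu=1$ for $\nu\in P$.

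An element $\sigma\ne e$ of $\Gamma$ therefore acts on $\mathcal O_\nu$ by a root of unity $a(\nu)$, and $a(\nu+\nu')=a(\nu)a(\nu')$. This extends to a character of $\mathbb Z^n=P-P$, so $a(\nu)=t^\nu$ for some $t\in(S^1)^n$. Then $\sigma$ and $t$ act identically on $\Omega$, a contradiction. ∎

## 5. Realization by bounded domains

The manifold of Theorem 4.2 can be placed inside any invariant neighbourhood of the core. So it suffices to find, for $m\ge2n+3$, one such neighbourhood which is biholomorphic to a bounded open subset of $\mathbb C^m$.

In this section $X=X_c$ is a tube in $Z_{n+1}$, with $c\le c^*$, and $N=2n+2$. Call a function $f$ on $X$ *tempered* if on each $G$-bounded set $|f|\le e^{C\tau}$ for some $C$. Equivalently, $|f|\le e^{\lambda\tau}$ for some continuous invariant $\lambda$. Let $\mathcal R$ be the ring of tempered holomorphic functions. We need three facts.

**(T1)** A measurable tempered function is integrable against $e^{-\lambda\tau}dV$ for some continuous invariant $\lambda$. This follows from (2.4).

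**(T2)** A holomorphic function in some $L^2(e^{-\lambda\tau})$ belongs to $\mathcal R$, and $\mathcal R$ is closed under differentiation along the invariant frame. This follows from (2.3) and Cauchy's estimates on translates of fixed coordinate balls.

**(T3)** If $f\in\mathcal R^r$ and $1/|f|$ is tempered, then $\sum f_jg_j=1$ for some $g_j\in\mathcal R$.

To prove (T3), put $p=\min(n+1,r-1)$. We use Skoda's division theorem ([Sk], [De]), in the following form for a Stein manifold with a holomorphic volume form. If $\varphi$ is psh and $\int|f|^{-2p-4}e^{-\varphi}dV<\infty$, then there are holomorphic $g_j$ with
$$\sum f_jg_j=1,\qquad\int|g|^2|f|^{-2p-2}e^{-\varphi}dV<\infty.$$
By (T1) and (2.2), the integrability hypothesis holds for $\varphi=\lambda\tau$ with some smooth invariant psh $\lambda$. The form $i\partial\bar\partial(\lambda\tau)$ is $\tau\, i\partial\bar\partial\lambda\geq0$ plus moderate terms. So adding a function from (2.2) makes $\lambda\tau$ psh. Skoda's theorem and (T2) now give (T3).

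The next lemma is a quantitative general position statement. We apply it to three manifolds $Q$:
$$X,\qquad X\times\{\zeta\in\mathbb C^n:|\zeta|=1\},\qquad X_2=\{(x,x')\in X\times X:z(x)=z(x')\}.$$
Each has real dimension at most $4n+2=2N-2$ and carries the induced metric. The second is omitted when $n=0$. On $X_2$ we use the group $G\times G$ and the function $\tau(x)+\tau(x')$ in place of $G$ and $\tau$. With these conventions, the definition of temperedness and the proofs of (2.4) and (T1) apply to each $Q$.

**Lemma 5.1.** *Suppose $\dim_{\mathbb R}Q\le2r-2$, and put $b=2r-1$. Let $\gamma:Q\to[0,1]$ be 2-Lipschitz. Let $f:Q\to\mathbb C^r$ be a random smooth map such that $|df|$ is almost surely tempered. If the expectation $\mathbb E\,(\gamma/|f|)^b$ is tempered on $\{\gamma>0\}$, then almost surely $\gamma^b/|f|$ is tempered there.*

*Proof.* By (T1) and Fubini's theorem, there is a continuous invariant $\lambda$ such that almost surely
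$$\int_{\{\gamma>0\}}(\gamma/|f|)^be^{-\lambda\tau}<\infty.$$
Fix such an $f$ with $|df|$ tempered, and let $x$ range over a $G$-bounded set. For a suitable $C$, the number $R=e^{C\tau(x)}$ has the following properties. It is at least $4$. On the ball of radius $1/R$ about $x$, we have $|df|\le R$, and the integral of $(\gamma/|f|)^b$ is at most $R$. Concentric balls of radius $\epsilon\le1/R$ have volume at least $C^{-1}\epsilon^{\dim Q}\ge C^{-1}\epsilon^{b-1}$.

If $|f(x)|\ge\gamma(x)>0$, then $\gamma(x)^b/|f(x)|\le1$. Otherwise take $|f(x)|<t\le\gamma(x)$. On the ball of radius $t/R$ we have $|f|\le2t$ and $\gamma\ge\gamma(x)/2$. Hence
$$R\ge C^{-1}(t/R)^{b-1}\big(\gamma(x)/4t\big)^b,$$
that is, $\gamma(x)^b/t\le C(4R)^b$. Let $t$ decrease to $|f(x)|$. ∎

Put $\gamma(x,x')=\min(1,\operatorname{dist}_\omega(x,x'))$, where the distance is taken in $X$.

**Proposition 5.2.** *There is a holomorphic map $F:X\to\mathbb C^N$ with the following property. Let $A$ be the $N\times n$ matrix $(\xi_1F,\dots,\xi_nF)$. For each compact $K\subset X$ there is $C$ such that, for all $x,x'\in G\cdot K$,*
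$$e^{-C\tau(x)}\le|F(x)|\le Ce^{-\tau(x)/2},\tag{5.1}$$
$$|A(x)\zeta|\ge e^{-C\tau(x)}|\zeta|\qquad(\zeta\in\mathbb C^n),\tag{5.2}$$
$$|F(x)-F(x')|\ge\gamma(x,x')^{2N-1}e^{-C(\tau(x)+\tau(x'))}\qquad\text{if }z(x)=z(x').\tag{5.3}$$

*Proof.* By (2.2), choose a smooth invariant $\varphi$ with $\varphi-2\tau$ strictly psh. Let $\mathcal H$ be the Hilbert space of holomorphic functions in $L^2(e^{2\tau-\varphi})$, and let $\operatorname{ev}_x\in\mathcal H^*$ be evaluation at $x$. The mean value inequality and (2.3) give
$$\|\operatorname{ev}_x\|\le Ce^{-\tau(x)}\ \text{ on }G\cdot K,\qquad\|f\circ a\|\le e^{\ell(a)}\|f\|\quad(a\in G).\tag{5.4}$$

The space $\mathcal H$ interpolates arbitrary 1-jets on any finite set. To see this, take a compactly supported function $\psi$, smooth off the set, which equals $(n+2)\log|t|^2$ in local coordinates $t$ centred at each of its points. For large $C$, the function $\varphi'=\psi+Cq_0$ is psh, and it is bounded above. Cut off local holomorphic representatives of the jets, and correct them by (2.5) with the weights $\varphi-2\tau$ and $\varphi'$. The correction lies in $L^2(e^{2\tau-\varphi})$ and has zero 1-jet at each point.

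So $x\mapsto\operatorname{ev}_x$ is a nowhere zero, injective holomorphic immersion. Consider the functionals
$$\operatorname{ev}_x,\qquad f\mapsto\sum\zeta_j\,\xi_jf(x)\quad(|\zeta|=1),\qquad\frac{\operatorname{ev}_x-\operatorname{ev}_{x'}}{\gamma(x,x')}\quad(x'\ne x).\tag{5.5}$$
Their norms have a positive lower bound for $x\in K$ and $x'\in G\cdot K$. This follows from compactness when $x'$ stays in a compact set. For $x'$ outside a large compact set, (5.4) gives $\|\operatorname{ev}_{x'}\|\le\frac12\min_K\|\operatorname{ev}_x\|$, which suffices. Translating by $G$ and using (5.4) and (2.3), we find that the norms of (5.5) are at least $C^{-1}e^{-\tau(x)}$ for all $x,x'\in G\cdot K$.

Let $(f_\nu)$ be an orthonormal basis of $\mathcal H$. Let $a_\nu$ be independent standard complex Gaussian vectors in $\mathbb C^N$, and put $F=\sum a_\nu f_\nu$. Since $\sum|f_\nu(x)|^2=\|\operatorname{ev}_x\|^2$, (5.4) and (2.4) give a continuous invariant $\lambda$ with
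$$\sum_\nu\int|f_\nu|^2e^{\tau-\lambda}dV<\infty.$$
So the series converges, in mean square and almost surely, in the space of holomorphic maps in $L^2(e^{\tau-\lambda})$. The mean value inequality gives the upper bound in (5.1). In particular, $F$ and $dF$ are almost surely tempered.

If $L$ is one of the functionals (5.5), then $LF$ is distributed as $\|L\|$ times a standard Gaussian vector. Since $2N-1<\dim_{\mathbb R}\mathbb C^N$,
$$\mathbb E\,|LF|^{-(2N-1)}=C_N\|L\|^{-(2N-1)},\qquad C_N<\infty.$$
This is tempered on the corresponding manifold $Q$. Apply Lemma 5.1 to $F(x)$, to $A(x)\zeta$, and to $F(x)-F(x')$, taking the constant $1$ in place of $\gamma$ in the first two cases. All three lower bounds hold almost surely. ∎

**Lemma 5.3.** *There is an $N\times(n+2)$ matrix $B$ over $\mathcal R$ with $(A\ B)\in GL_N(\mathcal R)$.*

*Proof.* We follow the stable range argument of Bass [Ba]. Consider a column $(f,g)\in\mathcal R^r\times\mathcal R$ with $r\ge n+2$, such that $1/(|f|+|g|)$ is tempered. For $a$ uniformly distributed in the unit ball of $\mathbb C^r$,
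$$\mathbb E\,|f+ag|^{-(2r-1)}\le C_r(|f|+|g|)^{-(2r-1)}.$$
Indeed, where $|f|\ge2|g|$ we have $|f+ag|\ge|f|/2$. Elsewhere, use the local integrability of $|a|^{-(2r-1)}$.

Since $\dim_{\mathbb R}X\le2r-2$, Lemma 5.1 gives an $a$ for which $1/|f+ag|$ is tempered. By (T3), the entries of $f+ag$ generate the unit ideal. Row operations over $\mathcal R$ therefore carry $(f,g)$ to $(f+ag,g)$, then to $(f+ag,1)$, and then to the first basis vector.

By (5.2), this applies to the first column of $A$. Column operations then clear the rest of the first row. A bound of the form (5.2) survives multiplication on either side by invertible matrices over $\mathcal R$, and it passes to the remaining block. So we may repeat the process. The successive columns have lengths $N,N-1,\dots,n+3$, all of which are allowed.

We obtain $PAP'=\binom{I_n}{0}$ with $P$ and $P'$ invertible over $\mathcal R$. Take $B=P^{-1}\binom{0}{I_{n+2}}$. If $n=0$, take $B=I_2$. ∎

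Define
$$\Psi:X\times\mathbb C^{n+2}\to\mathbb C^{2n+3},\qquad\Psi(x,w)=\big(z(x),\,F(x)+B(x)w\big).$$
Put $X'=X_{c/2}$ and $X'_j=X'\cap\{j\le\operatorname{Re}z\le j+1\}$. Each $X'_j$ is $G$-bounded in $X$.

**Lemma 5.4.** *For each $j\in\mathbb Z$ there is $L_j>0$ such that, on the set*
$$\{(x,w):x\in X'_j,\ |w|<e^{-L_j\tau(x)}\},$$
*the map $\Psi$ is injective and $|B(x)w|\le1$.*

*Proof.* The constants $C_i$ below depend on $j$ but not on $L=L_j$. The bound on $|Bw|$ holds for large $L$ because $B$ is tempered.

In the invariant frame, $d\Psi(x,0)$ is block triangular with diagonal blocks $1$ and $(A\ B)$. So its inverse is tempered. Use translates of finitely many fixed coordinate balls as charts around the points $x\in X'_j$. In these charts, the second derivatives of $\Psi$ for $|w|\le1$ are at most $e^{C_0\tau(x)}$. By the quantitative inverse function theorem, $\Psi$ is injective on
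$$\{(x',w'):\gamma(x,x')<e^{-C_1\tau(x)},\ |w'|<e^{-C_1\tau(x)}\}.\tag{5.6}$$

Suppose now that $\Psi(x,w)=\Psi(x',w')$ for two points of the set in the statement, with $\tau(x)\le\tau(x')$. Then $z(x)=z(x')$, and for large $L$,
$$|F(x)-F(x')|\le|B(x)w|+|B(x')w'|\le2e^{(C_2-L)\tau(x)}.$$
By the lower bound in (5.1), this is at most $|F(x)|/2$ when $L$ is large. So $|F(x')|\ge|F(x)|/2$, and the two bounds in (5.1) give $\tau(x')\le C_3\tau(x)$. Now (5.3) yields
$$\gamma(x,x')^{2N-1}\le e^{(C_4-L)\tau(x)}.$$
For large $L$ both points lie in (5.6), so they coincide. ∎

The radius in Lemma 5.4 is not invariant. The function $h$ of Proposition 2.4 lets us rescale it holomorphically.

*Proof of Theorem B.* We first note that for any real numbers $\mu_j$ there is an entire function $\kappa$ with
$$\operatorname{Re}\kappa>\mu_j\quad\text{on }\Lambda\cap\{j\le\operatorname{Re}s\le j+1\},\qquad j\in\mathbb Z.\tag{5.7}$$
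Indeed, the complement of the filled chain $\widehat\Lambda=\{|\cos s|\le1\}$ in the Riemann sphere is connected, and is locally connected at $\infty$. By Arakelyan's theorem [Ar], every continuous function on $\widehat\Lambda$ which is holomorphic in its interior is then a uniform limit of entire functions. Apply this to a function which is complex affine on each filled oval and takes sufficiently large real values at the points of $\pi\mathbb Z$.

Choose $\kappa_1,\kappa_2,\kappa_3$ successively, satisfying (5.7) with $\mu_j$ equal to
$$L_j,\qquad\sup_{X'_j}|\kappa_1(z)(h-\tau)|,\qquad\log\Big(1+\sup_{X'_j}|F|\Big),$$
respectively. These inequalities persist with $\Lambda$ replaced by an open neighbourhood $O$. The set $X''=X'\cap z^{-1}(O)$ is an invariant neighbourhood of the core. The holomorphic function $H=\kappa_1(z)h+\kappa_2(z)$ satisfies $\operatorname{Re}H\ge L_j\tau$ on $X''\cap X'_j$.

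Let $\mathbb B^k$ denote the unit ball of $\mathbb C^k$. On $X''\times\mathbb B^{n+2}$ consider the holomorphic map
$$(x,w)\longmapsto\Big(\frac1{z(x)+2i},\ e^{-\kappa_3(z(x))}\big(F(x)+e^{-H(x)}B(x)w\big)\Big)\in\mathbb C\times\mathbb C^{N}.$$
Both components have norm at most $1$. Two points with the same image have the same value of $z$, so they coincide by Lemma 5.4. Source and target both have dimension $2n+3$, so the map is biholomorphic onto a bounded open set.

For $m\ge2n+3$, the set $X''\times\mathbb B^{n+2}\times\mathbb B^{m-2n-3}$ is thus an invariant neighbourhood of the core of $Z_m$ which is biholomorphic to a bounded open subset of $\mathbb C^m$. By Lemma 2.1 it contains a tube $X_{c'}\subset Z_m$ to which §4 applies. The image of the domain $\Omega\subset X_{c'}$ of Theorem 4.2 is the required bounded domain. ∎

## References

[Ar] N. U. Arakelyan, *Uniform approximation on closed sets by entire functions*, Izv. Akad. Nauk SSSR Ser. Mat. 28 (1964).

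[B-B-D] D. Barrett, E. Bedford and J. Dadok, *$\mathbb T^n$-actions on holomorphically separable complex manifolds*, Math. Z. 202 (1989).

[Ba] H. Bass, *K-theory and stable algebra*, Publ. Math. IHÉS 22 (1964).

[B-D] E. Bedford and J. Dadok, *Bounded domains with prescribed group of automorphisms*, Comment. Math. Helv. 62 (1987), 561–572.

[B-C] B. Berndtsson and Ph. Charpentier, *A Sobolev mapping property of the Bergman kernel*, Math. Z. 235 (2000).

[Br] A. Brudnyi, *On holomorphic functions of slow growth on coverings of strongly pseudoconvex manifolds*, J. Funct. Anal. 249 (2007), 354–371.

[De] J.-P. Demailly, *Estimations $L^2$ pour l'opérateur $\bar\partial$ d'un fibré vectoriel holomorphe semi-positif au-dessus d'une variété kählérienne complète*, Ann. Sci. École Norm. Sup. 15 (1982). See also *Complex Analytic and Differential Geometry*, Chapter VIII.

[D-G] F. Docquier and H. Grauert, *Levisches Problem und Rungescher Satz für Teilgebiete Steinscher Mannigfaltigkeiten*, Math. Ann. 140 (1960).

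[Gr] L. Greenberg, *Conformal transformations of Riemann surfaces*, Amer. J. Math. 82 (1960).

[G-H-S] M. Gromov, G. Henkin and M. Shubin, *Holomorphic $L^2$ functions on coverings of pseudoconvex manifolds*, Geom. Funct. Anal. 8 (1998).

[K] S.-J. Kan, *Complete hyperbolic Stein manifolds with prescribed automorphism groups*, Comment. Math. Helv. 82 (2007), 371–383.

[Ko] S. Kobayashi, *Hyperbolic Complex Spaces*, Springer, 1998.

[N] T. Napier, *Convexity properties of coverings of smooth projective varieties*, Math. Ann. 286 (1990).

[S-Z] R. Saerens and W. Zame, *The isometry groups of manifolds and the automorphism groups of domains*, Trans. Amer. Math. Soc. 301 (1987).

[S-T1] G. Shabat and A. Tumanov, *Realization of linear Lie groups by biholomorphic automorphisms of bounded domains*, Funct. Anal. Appl. 24 (1990).

[S-T2] G. Shabat and A. Tumanov, *Non-linear Lie groups that can be realized as automorphism groups of bounded domains*, arXiv:2406.09600.

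[S-T3] G. Shabat and A. Tumanov, *Realizing semisimple Lie groups as holomorphic automorphism groups of bounded domains*, arXiv:2504.03134.

[Si] N. Sibony, *A class of hyperbolic manifolds*, in Ann. of Math. Stud. 100, Princeton Univ. Press, 1981.

[Sk] H. Skoda, *Morphismes surjectifs de fibrés vectoriels semi-positifs*, Ann. Sci. École Norm. Sup. 11 (1978).

[W1] J. Winkelmann, *Realizing countable groups as automorphism groups of Riemann surfaces*, Doc. Math. 6 (2001).

[W2] J. Winkelmann, *Realizing connected Lie groups as automorphism groups of complex manifolds*, Comment. Math. Helv. 79 (2004), 285–299.
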